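\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\thbar}{\bar\vartheta}
\setlist{itemsep=2pt,topsep=4pt}
\title{Exponential gaps for the Shannon capacity\\ of unions and categorical products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Shannon conjectured that the capacity of a disjoint union of graphs is the sum
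of their capacities. Alon disproved this in 1998 with two graphs of capacity at
most $k$ whose union has capacity $k^{\Omega(\log k/\log\log k)}$. We show that
the gap can be exponential: for every prime $p$ there are explicit graphs $G,H$
with
\[
 \Theta(G)\le p^2,\qquad \Theta(H)\le p^2,\qquad
 \Theta(G\sqcup H)\ge2^{(p+3)/2}.
\]
The same graphs give an exponential failure of Hedetniemi's identity for the
Shannon OR-capacity, when several factors are allowed. For every large $m$
there are at most $\log_2m$ graphs, each of OR-capacity at least $m$, whose
categorical product has OR-capacity at most $(\log m)^{2+o(1)}$. As a
consequence, the Shannon capacity of a single graph can be exponentially
smaller than its Lov\'asz number and than its fractional Haemers bound over
every field.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

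Graphs in this paper are finite, undirected and loopless, and $x\sim y$ means
that $x$ and $y$ are adjacent. The vertices of the categorical product
$X_1\times\cdots\times X_n$ are the tuples of vertices of the factors. Two
tuples are adjacent when they are adjacent in every coordinate. The symbol
$\sqcup$ denotes disjoint union, and $\overline X$ is the complement of $X$.

Every graph parameter $\pi$ that is monotone under homomorphisms satisfies
\begin{equation}\label{eq:hed}
 \pi(X_1\times\cdots\times X_n)\le\min_i\pi(X_i).
\end{equation}
Hedetniemi conjectured equality for the chromatic number, and
Shitov~\cite{Shitov} found a counterexample. Equality does hold for the
fractional chromatic number~\cite{Zhu} and for the Lov\'asz number of the
complement~\cite{GRSS}. Two of the cases listed as open in the
survey~\cite{ZhuSurvey} were recently decided by Zeiss. Equality fails for the
quantum chromatic number~\cite{ZeissQ}, and it fails for the Shannon
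OR-capacity~\cite{ZeissC}, which answers a question of Simonyi~\cite{Simonyi}.
The next question is how large such a failure can be. For the capacity, Zeiss
gives two factors of capacity at least $m$ whose product has capacity at most
$\exp((\log m)^{1/2+o(1)})$ \cite[Section~3.2]{ZeissC}.

That construction rests on Alon's counterexample~\cite{Alon} to Shannon's
conjecture~\cite{Shannon} that capacity is additive under disjoint union. Alon
found two graphs of capacity at most $k$ whose union has capacity at least
\[
 k^{(1+o(1))\log k/(8\log\log k)},
\]
and asked how large the capacity of such a union can be. We are not aware of an
earlier lower bound that is more than quasi-polynomial in $k$. In this paper we
obtain an exponential gap for the union of two graphs, and an exponential gap
in \eqref{eq:hed} for logarithmically many factors.

\paragraph{Shannon capacity.}
The \emph{OR-product} $X\vee Y$ has vertex set $V(X)\times V(Y)$, and two pairs
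are adjacent when they are adjacent in at least one coordinate. With $\omega$
denoting the clique number, the \emph{OR-capacity} of $X$ is
\[
 C(X)=\lim_{t\to\infty}\omega(X^{\vee t})^{1/t}
     =\sup_{t\ge1}\omega(X^{\vee t})^{1/t}.
\]
It is monotone under homomorphisms, and $C(K_m)=m$. The \emph{Shannon capacity}
of $G$ is $\Theta(G)=\sup_t\alpha(G^{\boxtimes t})^{1/t}$, where $\alpha$ is
the independence number and $\boxtimes$ is the strong product. Since
$\overline{G\boxtimes H}=\overline G\vee\overline H$, we have
$\Theta(G)=C(\overline G)$. We state results on unions for $\Theta$ and results
on categorical products for $C$, as is customary.

\paragraph{The Lov\'asz and Haemers bounds.}
Write $\thbar(X)=\vartheta(\overline X)$. Then
$C(X)\le\thbar(X)\le\chi(X)$ \cite{Lovasz}. Let $\F$ be a field. A
\emph{representation of $X$ in $\F^k$} consists of vectors $u_x,v_x\in\F^k$,
$x\in V(X)$, with
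\begin{equation}\label{eq:rep}
 u_x\cdot v_x\ne0,\qquad u_x\cdot v_y=0\quad(x\sim y).
\end{equation}
Let $R_\F(X)$ be the least $k$ for which one exists, and put
\[
 R^*_\F(X)=\inf_{d\ge1}R_\F(X[K_d])/d .
\]
Here $X[K_d]$ has vertices $(x,a)$ with $x\in V(X)$ and $1\le a\le d$, and
distinct vertices $(x,a),(y,b)$ are adjacent when $x=y$ or $x\sim y$. The
number $R_\F(\overline G)$ is the Haemers bound of $G$ \cite{Haemers}, and
$R^*_\F(\overline G)$ is its fractional Haemers bound \cite{Blasiak,BC}. Both
are upper bounds for $\Theta(G)$, and $R^*_\F\le R_\F$.

\paragraph{Main results.}
For a prime $p$ and an integer $w\ge p$, Section~\ref{sec:factors} defines
graphs $A_{p,w}$ and $B_{p,w}$. Each is a disjoint union of graphs on
$\{0,1\}^w$ in which adjacency depends only on the Hamming distance.

\begin{theorem}\label{thm:union}
Let $p$ be a prime and $w=p^2-1$. The graphs $G=\overline{A_{p,w}}$ and
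$H=\overline{B_{p,w}}$ satisfy
\begin{enumerate}[(a)]
\item $\Theta(G)\le p^2$ and $\Theta(H)\le p^2$;
\item $\Theta(G\boxtimes H)\ge2^{p+1}$ and $\Theta(G\sqcup H)\ge2^{(p+3)/2}$.
\end{enumerate}
Consequently, the disjoint union of two graphs of Shannon capacity at most $k$
can have Shannon capacity at least $2^{(1/2-o(1))\sqrt k}$.
\end{theorem}

For example, $p=61$ gives two graphs of capacity at most $3721$ whose union has
capacity at least $2^{32}$. The second theorem concerns \eqref{eq:hed}.

\begin{theorem}\label{thm:product}
Let $m$ be a sufficiently large integer and $L=\log_2m$. There are graphs
$X_1,\ldots,X_n$ with $n\le L$ and $\min_iC(X_i)=m$ whose product
$Z=X_1\times\cdots\times X_n$ satisfies
\begin{enumerate}[(a)]
\item $C(Z)\le9(L\ln L)^2$;
\item $\thbar(Z)=m$, and $R^*_\F(Z)\ge m/L$ for every field $\F$.
\end{enumerate}
\end{theorem}

Passing to the complement of $Z$ shows that the standard upper bounds for the
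Shannon capacity can all be exponentially far from it on the same graph.

\begin{corollary}\label{cor:bounds}
For every sufficiently large $k$ there is a graph $G$ with $\Theta(G)\le k$
such that $\vartheta(G)$ and the fractional Haemers bounds of $G$ over all
fields are at least $2^{\sqrt k/(3\ln k)}$.
\end{corollary}

Theorem~\ref{thm:product} is an instance of the following statement, which
allows any number of factors.

\begin{theorem}\label{thm:general}
Let $p_1,\ldots,p_s$ be distinct primes, and let $w$ be an integer with
$p_i\le w$ for all $i$ and $w<p_ip_l$ for all $i\ne l$. Put
$X_i=A_{p_i,w}\sqcup B_{p_i,w}$ and $N_i=p_i-1+\lfloor w/p_i\rfloor$. Let $m$
be a positive integer with $m\le2^{w/N_i}$ for all $i$, and let
$Z=X_1\times\cdots\times X_s\times K_m$. Then
\begin{enumerate}[(a)]
\item $C(X_i)\ge m$ for every $i$;
\item $C(Z)\le2(w+1)\,m^{1/(s+1)}$;
\item $\thbar(Z)=m$, and $R^*_\F(Z)\ge m/(s+1)$ for every field $\F$.
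\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:scope}
(i) Theorem~\ref{thm:union} does not decide whether $\Theta(G\sqcup H)$ is
bounded by some function of $\Theta(G)$ and $\Theta(H)$.
Theorem~\ref{thm:product} uses a growing number of factors. It does not improve
the two-factor bound of~\cite{ZeissC}, and it leaves open the weak Hedetniemi
conjecture for $C$ posed there.

(ii) Since $\thbar(Z)=m$ and $Z$ maps to $K_m$, every parameter between
$\thbar$ and $\chi$ takes the value $m$ on $Z$. The quantum chromatic numbers
considered in~\cite{ZeissQ} are such parameters, so for them these examples
give equality in \eqref{eq:hed}.

(iii) With $O(\log k)$ summands in place of two, the exponent in
Theorem~\ref{thm:union} rises to $\Omega(k/\log^2k)$; see
Appendix~\ref{sec:more}.
\end{remark}

\paragraph{Overview of the proof.}
The proofs are elementary. Let $d(x,y)$ be the Hamming distance on
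$\{0,1\}^w$. For every integer $r$, the matrix $(d(x,y)-r)_{x,y}$ has rank at
most $w+1$ over every field.

\emph{The union.} Alon's method, which builds on Frankl and Wilson~\cite{FW},
covers a complete graph by two graphs that have small rank over different
fields. In our setting it reads as follows. Take $w\approx p^2$. The pairs whose
distance is not divisible by $p$ form a graph that is represented over $\F_p$
by $\prod_{r=1}^{p-1}(d(x,y)-r)$. The remaining pairs have only about $p$
different distances, so a similar product represents them over $\Q$. Both
products have rank at most about $w^p$, and the complete graph has $2^w$
vertices. This gap is quasi-polynomial.

We do not multiply the linear factors. Each factor defines its own graph, and we
take the disjoint union of the graphs that belong to the same field. The value
of $R_\F$ on a disjoint union is the maximum of its values on the parts, so it
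remains at most $w+1$. A code can still use all the parts, one in each
coordinate. The effect is to take a $p$th root of both sides of the gap. The
upper bound $w^p$ becomes $w$, and the lower bound $2^w$ becomes
$2^{w/p}\approx2^{\sqrt w}$.

\emph{The product.} We use one such pair of graphs for each of the primes
$p_1,\ldots,p_s$. The graph $A_{p_i,w}$ has small rank over $\F_{p_i}$, while
$B_{p_i,w}$ has small rank over $\Q$ and over every $\F_{p_l}$ with $l\ne i$.
The categorical product splits into $2^s$ parts, and each part has small rank
over all but at most one of these $s+1$ fields. The factor $K_m$ limits the
rank over the exceptional field to $m$. Averaging over the fields then reduces
$m$ to $m^{1/(s+1)}$.

Two ingredients are taken from~\cite{ZeissC}. One is the code that places the
members of an edge cover in different coordinates. The other is the use of a
complete factor together with an average over fields, which is derived there
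from Vrana's interpolation of spectral points~\cite{Vrana}; we give a direct
counting proof that loses a factor of two. The new steps are the splitting into
linear factors and the product over many primes.

\paragraph{Outline.}
Section~\ref{sec:rank} collects the properties of $R_\F$, and
Section~\ref{sec:factors} defines the graphs and their codes.
Section~\ref{sec:product} bounds the capacity of the product from above.
Section~\ref{sec:haemers} prepares the lower bound on its fractional Haemers
bounds. The theorems are assembled in Section~\ref{sec:proofs}, and open
problems follow in Section~\ref{sec:conclusion}.

\section{The rank bound}\label{sec:rank}

The following facts are standard; part~(c) is Haemers's
argument~\cite{Haemers}.

\begin{lemma}\label{lem:rank}
Let $\F$ be a field.
\begin{enumerate}[(a)]
\item If there is a homomorphism $X\to Y$, then $R_\F(X)\le R_\F(Y)$. Moreover
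$R_\F(K_m)\le m$.
\item $R_\F(X\sqcup Y)=\max\{R_\F(X),R_\F(Y)\}$.
\item $\omega(Y_1\vee\cdots\vee Y_t)\le\prod_jR_\F(Y_j)$. In particular
$C(X)\le R_\F(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Compose a representation of $Y$ with the homomorphism. For $K_m$ take
$u_x=v_x$ to be the standard basis vectors of $\F^m$.

(b) Pad the shorter representation with zeros, so that both lie in the same
space. Condition \eqref{eq:rep} relates no vertex of $X$ to a vertex of $Y$, so
together they represent $X\sqcup Y$. The reverse inequality follows from (a).

(c) Choose an optimal representation $(u^j,v^j)$ of each $Y_j$. For a vertex
$x=(x_1,\ldots,x_t)$ put $U_x=\bigotimes_ju^j_{x_j}$ and
$V_x=\bigotimes_jv^j_{x_j}$. Then
$U_x\cdot V_y=\prod_ju^j_{x_j}\cdot v^j_{y_j}$ is nonzero for $x=y$ and zero
for $x\sim y$. Hence the vectors $V_x$ of a clique are linearly independent.
They lie in a space of dimension $\prod_jR_\F(Y_j)$.
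\end{proof}

\section{The factors}\label{sec:factors}

Fix a prime $p$ and an integer $w\ge p$. We use two families of graphs on the
vertex set $\{0,1\}^w$:
\begin{center}
\begin{tabular}{lll}
\toprule
Graph & Range of the index & $x\sim y$ if and only if\\
\midrule
$D_r$ & $1\le r\le p-1$ & $d(x,y)\equiv r\pmod p$\\
$E_j$ & $1\le j\le\lfloor w/p\rfloor$ & $d(x,y)=jp$\\
\bottomrule
\end{tabular}
\end{center}
We call these $p-1+\lfloor w/p\rfloor$ graphs the \emph{layers} for $(p,w)$.
They have no loops, and every translation of $\{0,1\}^w$ modulo $2$ is an
automorphism of each of them. Any two distinct points of $\{0,1\}^w$ are
adjacent in one of the layers, because their distance lies between $1$ and $w$.
Taking a separate copy of the vertex set for each layer, put
\[
 A_{p,w}=\bigsqcup_{r=1}^{p-1}D_r,\qquad
 B_{p,w}=\bigsqcup_{j=1}^{\lfloor w/p\rfloor}E_j .
\]

\begin{lemma}\label{lem:linear}
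The following hold.
\begin{enumerate}[(a)]
\item $R_{\F_p}(A_{p,w})\le w+1$.
\item $R_\F(B_{p,w})\le w+1$ if $\F=\Q$, and also if $\F=\F_q$ for a prime
$q\ne p$ with $w<pq$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $|x|$ be the number of ones in $x$. For an integer $a$ define the integer
vectors
\[
 u_x=(1-2x_1,\ldots,1-2x_w,\ |x|-a),\qquad v_y=(y_1,\ldots,y_w,\ 1).
\]
Then
\[
 u_x\cdot v_y=|x|+|y|-2\sum_ix_iy_i-a=d(x,y)-a,
\]
and in particular $u_x\cdot v_x=-a$.

For (a) take $a=r$ and reduce modulo $p$. The product vanishes on the edges of
$D_r$, and $-r\ne0$ in $\F_p$. Hence $R_{\F_p}(D_r)\le w+1$.

For (b) take $a=jp$. The product vanishes on the edges of $E_j$ over every
field. The number $jp$ is nonzero in $\Q$. It is nonzero in $\F_q$ as well,
because $q\ne p$ and $1\le j\le w/p<q$. Hence $R_\F(E_j)\le w+1$.

In both cases Lemma~\ref{lem:rank}(b) gives the bound for the disjoint union.
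\end{proof}

\begin{lemma}\label{lem:code}
Let $a=p-1$ and $b=\lfloor w/p\rfloor$. The graph
$A_{p,w}^{\vee a}\vee B_{p,w}^{\vee b}$ contains a clique of order $2^w$.
Consequently $C(A_{p,w}\sqcup B_{p,w})\ge2^{w/(a+b)}$.
\end{lemma}
\begin{proof}
To $x\in\{0,1\}^w$ assign the word whose entries are the copies of $x$ in
$D_1,\ldots,D_a,E_1,\ldots,E_b$, in this order. Two distinct points are
adjacent in some layer, so their words are adjacent in the corresponding
coordinate. These $2^w$ words form the required clique. They also form a clique
in $(A_{p,w}\sqcup B_{p,w})^{\vee(a+b)}$.
\end{proof}

\section{The capacity of the product}\label{sec:product}

\begin{lemma}\label{lem:average}
Let $s,k,m\ge1$ be integers, let $\F^{(0)},\ldots,\F^{(s)}$ be fields, and let
$Y=Y_0\sqcup\cdots\sqcup Y_s$. Suppose that $R_{\F^{(l)}}(Y_i)\le k$ whenever
$i\ne l$. Then
\[
 C(Y\times K_m)\le2k\,m^{1/(s+1)} .
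\]
\end{lemma}
\begin{proof}
Let $\mathcal C$ be a clique in $(Y\times K_m)^{\vee t}$. Each entry of a word
in $\mathcal C$ lies in exactly one of the $s+1$ graphs $Y_l\times K_m$. For
each word choose $l$ such that the set $T$ of positions with an entry in
$Y_l\times K_m$ has at most $t/(s+1)$ elements. Partition $\mathcal C$
according to the pair $(l,T)$. There are at most $(s+1)2^t$ classes.

The class of $(l,T)$ is a clique in an OR-product of $t$ graphs. At the
positions in $T$ the graph is $Y_l\times K_m$. It maps to $K_m$, so its value
of $R_{\F^{(l)}}$ is at most $m$. At the other positions the graph is
$(\bigsqcup_{i\ne l}Y_i)\times K_m$. It maps to $\bigsqcup_{i\ne l}Y_i$, so its
value of $R_{\F^{(l)}}$ is at most $k$ by Lemma~\ref{lem:rank}(a) and~(b). By
Lemma~\ref{lem:rank}(c) the class has at most $m^{|T|}k^{t-|T|}$ words.
Therefore
\[
 |\mathcal C|\le(s+1)\,2^t\,m^{t/(s+1)}k^t .
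\]
Take $t$th roots and let $t\to\infty$.
\end{proof}

\begin{proposition}\label{prop:product}
In the setting of Theorem~\ref{thm:general},
$C(Z)\le2(w+1)m^{1/(s+1)}$.
\end{proposition}
\begin{proof}
Write $A_i=A_{p_i,w}$ and $B_i=B_{p_i,w}$. Let $\F^{(0)}=\Q$ and
$\F^{(l)}=\F_{p_l}$ for $1\le l\le s$. The categorical product distributes over
disjoint union, so
\[
 X_1\times\cdots\times X_s=\bigsqcup_{I\subseteq\{1,\ldots,s\}}W_I,
 \qquad W_I=\prod_{i\in I}B_i\times\prod_{i\notin I}A_i .
\]
Each $W_I$ maps to each of its factors. Hence
Lemmas~\ref{lem:rank}(a) and~\ref{lem:linear} give $R_{\F^{(l)}}(W_I)\le w+1$
in the following cases.
\begin{center}
\begin{tabular}{lll}
\toprule
Field & Condition on $I$ & Factor used\\
\midrule
$\F^{(0)}$ & $I$ contains some $i$ & $B_i$\\
$\F^{(l)}$, $l\ge1$ & $I$ contains some $i\ne l$ & $B_i$, as $w<p_ip_l$\\
$\F^{(l)}$, $l\ge1$ & $l\notin I$ & $A_l$\\
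\bottomrule
\end{tabular}
\end{center}
The only set not covered for $l=0$ is $I=\emptyset$, and the only set not
covered for $l\ge1$ is $I=\{l\}$. Put $Y_l=W_{\{l\}}$ for $l\ge1$, and let
$Y_0$ be the disjoint union of the remaining graphs $W_I$.
Lemma~\ref{lem:average} now applies with $k=w+1$.
\end{proof}

\section{The fractional Haemers bound of a product}\label{sec:haemers}

Fix a field $\F$. A \emph{subspace assignment} of $X$ in $\F^n$, $n\ge1$, is a
family of subspaces $P_x\subseteq\F^n$ such that
\begin{equation}\label{eq:assignment}
 P_x\cap\sum_{y\sim x}P_y=0\qquad(x\in V(X)).
\end{equation}
Its \emph{density} is the average of $(\dim P_x)/n$ over the vertices. Let
$\beta(X)$ be the supremum of these densities. The proof of part~(b) below is a
linear version of the decomposition of an independent set used by
Tardif~\cite{Tardif} and Zhu~\cite{Zhu} for the fractional chromatic number.

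\begin{lemma}\label{lem:beta}
The following hold.
\begin{enumerate}[(a)]
\item If $W$ is a subgraph of $X$ with at least one vertex, then
$R^*_\F(X)\ge1/\beta(W)$.
\item $\beta(X\times Y)\le\beta(X)+\beta(Y)$.
\item $\beta(K_m)\le1/m$.
\item If $W_1,\ldots,W_N$ are the layers for $(p,w)$, then
$\min_j\beta(W_j)\le2^{-w/N}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Given a representation of $X[K_d]$ in $\F^n$, let $P_x$ be the span of
$v_{x,1},\ldots,v_{x,d}$. The matrix $(u_{x,a}\cdot v_{x,b})_{a,b}$ is diagonal
and invertible. Thus $\dim P_x=d$, and the map $z\mapsto(u_{x,a}\cdot z)_a$ is
injective on $P_x$. This map vanishes on $P_y$ for $y\sim x$, which gives
\eqref{eq:assignment}. Restricting to $W$, we get $\beta(W)\ge d/n$.

(b) Let $(P_{x,y})$ be a subspace assignment of $X\times Y$. Put
\[
 M_{x,y}=\sum_{x'\sim x}P_{x',y},\qquad T_{x,y}=P_{x,y}\cap M_{x,y},
\]
and choose $S_{x,y}$ with $P_{x,y}=S_{x,y}\oplus T_{x,y}$.

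For fixed $y$, the family $(S_{x,y})_x$ is a subspace assignment of $X$.
Indeed, $\sum_{x'\sim x}S_{x',y}\subseteq M_{x,y}$, and
$S_{x,y}\cap M_{x,y}=S_{x,y}\cap T_{x,y}=0$.

For fixed $x$, the family $(T_{x,y})_y$ is a subspace assignment of $Y$.
Indeed,
\[
 \sum_{y'\sim y}T_{x,y'}\subseteq\sum_{y'\sim y}M_{x,y'}
 =\sum_{(x',y')\sim(x,y)}P_{x',y'},
\]
and the last space meets $P_{x,y}$ only in $0$.

Averaging $\dim P_{x,y}=\dim S_{x,y}+\dim T_{x,y}$ over $x$ and $y$ proves (b).

(c) For a complete graph, \eqref{eq:assignment} says that the sum of all $P_x$
is direct. Hence $\sum_x\dim P_x\le n$.

(d) For each $j$ take a subspace assignment $(P^j_x)$ of $W_j$, of density
$\delta_j$. Put $Q^j_x=\bigoplus_{z\in\{0,1\}^w}P^j_{x+z}$, with addition
modulo $2$. This is a subspace of the direct sum of $2^w$ copies of the ambient
space; let $n_j$ be the dimension of that sum. Translations are automorphisms
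of $W_j$, so $(Q^j_x)$ is a subspace assignment of $W_j$. Moreover
$\dim Q^j_x=\delta_jn_j$ for every $x$.

By \eqref{eq:assignment} there is a linear map $\Pi^j_x$ on $\F^{n_j}$ that is
the identity on $Q^j_x$ and zero on $Q^j_y$ for all neighbors $y$ of $x$ in
$W_j$. The map $\bigotimes_j\Pi^j_x$ is the identity on $\bigotimes_jQ^j_x$. It
is zero on $\bigotimes_jQ^j_y$ for every $y\ne x$, because $x$ and $y$ are
adjacent in some layer. Hence the sum of these $2^w$ tensor products is direct.
Comparing dimensions gives $2^w\prod_j\delta_j\le1$. Taking suprema, we obtain
$\prod_j\beta(W_j)\le2^{-w}$.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:union}]
Write $A=A_{p,w}$ and $B=B_{p,w}$. By Lemmas~\ref{lem:rank}(c)
and~\ref{lem:linear}, both $\Theta(G)=C(A)$ and $\Theta(H)=C(B)$ are at most
$w+1=p^2$.

Since $\lfloor w/p\rfloor=p-1$, Lemma~\ref{lem:code} gives a clique of order
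$2^w$ in $(A\vee B)^{\vee(p-1)}$. Hence
\[
 \Theta(G\boxtimes H)=C(A\vee B)\ge2^{(p^2-1)/(p-1)}=2^{p+1}.
\]
The strong product distributes over disjoint union, so
$(G\sqcup H)^{\boxtimes2t}$ contains the disjoint union of $\binom{2t}{t}$
copies of $(G\boxtimes H)^{\boxtimes t}$ as an induced subgraph. Taking $2t$th
roots of the independence numbers and letting $t\to\infty$, we get
\[
 \Theta(G\sqcup H)\ge2\sqrt{\Theta(G\boxtimes H)}\ge2^{(p+3)/2}.
\]
For the last assertion take the largest prime $p\le\sqrt k$. By the prime
number theorem, $p=(1-o(1))\sqrt k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Lemma~\ref{lem:code} gives $C(X_i)\ge2^{w/N_i}\ge m$, which is (a).
Proposition~\ref{prop:product} gives (b).

For (c) we use the identity $\thbar(X\times Y)=\min\{\thbar(X),\thbar(Y)\}$,
valid for all graphs $X,Y$ \cite[Theorem~4.6]{GRSS}. Since
$\thbar(X_i)\ge C(X_i)\ge m$ and $\thbar(K_m)=m$, it gives $\thbar(Z)=m$. Now
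fix a field $\F$. By Lemma~\ref{lem:beta}(d), each $X_i$ has a layer $W_i$ with
$\beta(W_i)\le2^{-w/N_i}\le1/m$. The graph
$W=W_1\times\cdots\times W_s\times K_m$ is a subgraph of $Z$, and
$\beta(W)\le(s+1)/m$ by Lemma~\ref{lem:beta}(b) and~(c). Hence
$R^*_\F(Z)\ge m/(s+1)$ by Lemma~\ref{lem:beta}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Put $P=\lceil L\ln L\rceil$, $w=P^2$ and $s=\lfloor L/2\rfloor$. By the prime
number theorem, the interval $(P,2P]$ contains
$(1+o(1))P/\ln P=(1+o(1))L$ primes. For large $m$ we can therefore choose
distinct primes $p_1,\ldots,p_s$ in it. They satisfy $p_i\le w<p_ip_l$.
Moreover $N_i\le3P$, so $2^{w/N_i}\ge2^{P/3}\ge m$ as soon as $\ln L\ge3$.

Thus Theorem~\ref{thm:general} applies. Put $n=s+1$ and $X_n=K_m$. Then
$L/2\le n\le L$ and $\min_iC(X_i)=m$. Since $m^{1/n}\le4$, we get
\[
 C(Z)\le8(P^2+1)\le9(L\ln L)^2
\]
for large $m$. Part (b) follows from Theorem~\ref{thm:general}(c).
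\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bounds}]
Apply Theorem~\ref{thm:product} with $m=2^L$ and
$L=\lfloor2\sqrt k/(3\ln k)\rfloor$, and put $G=\overline Z$. We have
$\ln L\le\frac12\ln k$, so $\Theta(G)\le9(L\ln L)^2\le k$. The bounds in
question are at least $2^L/L$, which exceeds $2^{\sqrt k/(3\ln k)}$ for large
$k$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Short codes cannot give much more than an exponential gap. Suppose that
$\Theta(G),\Theta(H)\le k$ for an integer $k$, and consider an independent set
in $(G\sqcup H)^{\boxtimes t}$ with $t\ge2$. Color each pair of its words by a
coordinate in which their entries are distinct and nonadjacent. A monochromatic
clique has at most $\alpha(G\sqcup H)\le2k$ elements. By the Erd\H{o}s--Szekeres
bound for multicolor Ramsey numbers, there are at most $t^{2kt}$ words. Hence a
code whose length is polynomial in $k$, as in Lemma~\ref{lem:code}, certifies a
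capacity of at most $2^{O(k\log k)}$. This suggests the following sharper form
of Alon's question.

\begin{question}
Do $\Theta(G)\le k$ and $\Theta(H)\le k$ imply
$\Theta(G\sqcup H)\le\exp(k^{O(1)})$? Can the exponent $\sqrt k$ in
Theorem~\ref{thm:union} be replaced by $k^{1-o(1)}$?
\end{question}

In Theorem~\ref{thm:general} we have no useful lower bound for
$C(X_1\times\cdots\times X_s)$. For this reason the factors cannot simply be
merged into two.

\begin{question}
Are there, for all large $m$, two graphs $X,Y$ with $C(X),C(Y)\ge m$ and
$C(X\times Y)\le(\log m)^{O(1)}$?
\end{question}

Our examples rely on the fact that the capacity of a disjoint union can far
exceed the capacities of its parts. The quantum chromatic number $\chi_q$ of a
disjoint union is the maximum over its parts, so the method does not apply to
the setting of~\cite{ZeissQ}.

\begin{question}
Can $\chi_q(X_1\times\cdots\times X_n)$ stay bounded while $\min_i\chi_q(X_i)$
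tends to infinity, either for $n=2$ or for growing $n$?
\end{question}

\appendix
\section{More than two summands}\label{sec:more}

\begin{proposition}
For every sufficiently large integer $k$ there are $s=O(\log k)$ graphs
$G_1,\ldots,G_s$ with $\Theta(G_i)\le k$ for all $i$ and
\[
 \Theta(G_1\sqcup\cdots\sqcup G_s)\ge2^{\Omega(k/\log^2k)} .
\]
\end{proposition}
\begin{proof}
Let $w=k-1$, and let $p_1<\cdots<p_s$ be the first $s$ primes, where $s$ is
minimal with $p_1\cdots p_s>w$. Chebyshev's estimate gives
$s\le p_s=O(\log k)$. Put $G_i=\overline{A_{p_i,w}}$. Then $\Theta(G_i)\le k$ by
Lemmas~\ref{lem:rank}(c) and~\ref{lem:linear}(a).

The graph $U=\bigsqcup_iA_{p_i,w}$ consists of
$N=\sum_i(p_i-1)=O(\log^2k)$ layers. The distance between two distinct points
of $\{0,1\}^w$ is positive and smaller than $p_1\cdots p_s$, so some $p_i$ does
not divide it. Hence the two points are adjacent in one of these layers. As in
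Lemma~\ref{lem:code}, placing the copies of $x$ in the $N$ layers into $N$
coordinates gives a clique of order $2^w$ in $U^{\vee N}$. Finally, $U$ is a
spanning subgraph of the complement of $G_1\sqcup\cdots\sqcup G_s$. Therefore
$\Theta(G_1\sqcup\cdots\sqcup G_s)\ge C(U)\ge2^{w/N}$.
\end{proof}

\end{document}
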